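\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{sat}{Theorem}[section]
\newtheorem{lem}[sat]{Lemma}
\newtheorem{kor}[sat]{Corollary}
\newtheorem{prop}[sat]{Proposition}
\theoremstyle{remark}
\newtheorem*{bem}{Remark}
\newtheorem{bei}{Example}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb C}
\newcommand{\BD}{\mathbb D}
\newcommand{\BH}{\mathbb H}
\newcommand{\BI}{\mathbb I}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\CG}{\mathcal G}
\newcommand{\CR}{\mathcal R}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\FX}{\mathfrak X}
\newcommand{\FQ}{\mathfrak q}
\newcommand{\FM}{\mathfrak m_{\mathrm{Thu}}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\PMap}{PMap}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
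\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Integral points of character varieties]{On the distribution of the integral points of character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the integral points on the $\SL_2$-character varieties of a compact oriented surface with prescribed boundary traces. Once the points lying on affine lines are removed, the number of those of height at most $B$ is either bounded or asymptotic to $c(\log B)^d$, where $d$ is the dimension. The proof extends Mirzakhani's curve counting theorem to representations which may have a kernel, and an infinite stabilizer in the mapping class group.
\end{abstract}

\maketitle

\section{Introduction}

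Fix a compact, connected, oriented surface $\Sigma$ of genus $g$ with $r\ge0$ boundary components, and suppose that $d=6g-6+2r$ is positive. A {\em curve} is an isotopy class of essential, non-peripheral, simple loops. A {\em simple multicurve} is a possibly empty sum of disjoint curves with positive integer weights. We write $\ML$ for the space of measured laminations, $\FM$ for the Thurston measure, $\iota$ for the intersection form, and $\PMap(\Sigma)$ for the pure mapping class group.

\subsection*{Distribution of integral points}
A {\em character} is the trace $x=\tr\rho$ of a representation $\rho:\pi_1\Sigma\to\SL_2\BC$. The characters with prescribed boundary traces $k\in\BC^r$ form an affine variety $\FX_k$ of dimension $d$, on which $\PMap(\Sigma)$ acts by $x\mapsto x\circ\phi$. A point of $\FX_k$ is {\em integral} if it takes only integer values.

When $\Sigma$ is a one-holed torus and $k=-2$, this variety is the Markoff surface $a^2+b^2+c^2=abc$. Zagier \cite{Zagier} proved that the number of its integral points with entries bounded by $B$ is asymptotic to a multiple of $(\log B)^2$; see \cite{Silverman,GS,GMR,Risager} for later developments. McShane and Rivin \cite{MR} read Zagier's result as a count of simple geodesics on a punctured torus, which makes it the first case of Mirzakhani's counting theorems \cite{M08,M16}. Our goal is to prove Zagier's theorem for all $\Sigma$ and all $k$.

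Some points have to be set aside. Call $x\in\FX_k$ {\em non-degenerate} if
\begin{itemize}
\item $x(\gamma)\ne\pm2$ for every curve $\gamma$, and
\item $x$ is irreducible on every piece of every pants decomposition.
\end{itemize}
This notion is due to Whang \cite{Whang descent}. He showed that, with a small adjustment for the Cayley cubic, the degenerate points are those lying on the image of a non-constant morphism $\mathbb A^1\to\FX_k$. Such affine lines can carry a power of $B$ many integral points. Whang also proved that the set $\FX_k^*(\BZ)$ of non-degenerate integral points consists of finitely many mapping class group orbits, and that $\FX_k$ is log Calabi--Yau when $r\ge1$ \cite{Whang CY}. For log Calabi--Yau varieties one expects the number of integral points off the affine lines to grow like a power of $\log B$; compare \cite{BW} in the case of cubic surfaces.

To state what happens we need one more piece of notation. Each curve gives a function $t_\gamma(x)=x(\gamma)$, and each simple multicurve $m=\sum n_i\gamma_i$ gives $t_m=\prod t_{\gamma_i}^{n_i}$. The $t_m$ are a basis of the coordinate ring $\CR_k$ of $\FX_k$. For $f=\sum c_mt_m\neq0$ and $\lambda\in\ML$ we set, as in \cite{MS},
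$$v_\lambda(f)=\max\{\iota(\lambda,m)\mid c_m\ne0\}.$$

\begin{sat}\label{main counting}
For every $k\in\BZ^r$ there is a constant $c(k)\ge0$, positive if and only if $\FX_k^*(\BZ)$ is infinite, such that for any non-zero generators $f_1,\dots,f_N$ of the algebra $\CR_k$ we have
\begin{multline*}
\lim_{B\to\infty}\frac{\big|\{x\in\FX_k^*(\BZ)\mid \max_i|f_i(x)|\le B\}\big|}{(\log B)^{d}}\\
=c(k)\cdot\FM\big(\{\lambda\in\ML\mid\max_i v_\lambda(f_i)\le1\}\big).
\end{multline*}
\end{sat}

The last factor is the volume of a compact rational polyhedron, and it is the only place where the choice of height enters. We will in fact find the joint distribution of the numbers $\log|f_i(x)|/\log B$ (Proposition \ref{prop values}), and this gives:

\begin{kor}\label{kor dense}
Let $\CZ\subset\FX^*_k(\BZ)$ be an infinite $\PMap(\Sigma)$-orbit, ordered by the height $\max_i|f_i|$.
\begin{enumerate}
\item Every non-zero $f\in\CR_k$ vanishes on a subset of $\CZ$ of density zero. In particular $\CZ$ is Zariski dense in $\FX_k$.
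\item For every $q\ge1$, the points of $\CZ$ are equidistributed among the residue classes modulo $q$ that $\CZ$ meets.
\end{enumerate}
\end{kor}

\subsection*{Distribution of multicurves}
Let $\ell_x(\gamma)$ be the logarithm of the spectral radius of $\rho(\gamma)$. It is half the translation length in $\BH^3$, and it differs from $\log^+|x(\gamma)|$ by at most $\log2$. Counting points in the orbit of $x$ thus amounts to finding the joint distribution of the numbers $\ell_x(\phi\gamma_1),\dots,\ell_x(\phi\gamma_n)$ as $\phi$ runs over the mapping class group.

For hyperbolic length and disjoint curves this distribution was found by Mirzakhani \cite{M16}, Arana-Herrera \cite{Arana} and Liu \cite{Liu}. Erlandsson and Souto \cite{ES} then treated all tuples of curves and all length functions which are continuous and positive on the space of currents. Their theorem applies to $\ell_x$ when $\rho$ is a quasi-isometric embedding \cite{EPS}. In general, however, $\rho$ may have a kernel, $\ell_x$ need be neither continuous nor positive, and the stabilizer of $x$ may be infinite. We show that the law found in \cite{ES} holds nevertheless.

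Call $D\subset\BC$ {\em admissible} if it meets every bounded set in finitely many points, and either $D\subset\BR$ or $D\cap(-2,2)=\emptyset$. For $k\in\BC^r$, let $\FX_k^*(D)$ be the set of non-degenerate $x\in\FX_k$ with $x(\gamma)\in D$ for all curves $\gamma$. A tuple $\vec\gamma=(\gamma_1,\dots,\gamma_n)$ of distinct curves is {\em disjoint} if its components are pairwise disjoint, and {\em generating} if the $t_{\gamma_i}$ generate $\CR_k$. We put $\ell_x(\vec\gamma)=(\ell_x(\gamma_i))_i$. Finally, let $\Gamma\subset\PMap(\Sigma)$ be a subgroup of finite index and $\Gamma_x$ the stabilizer of $x$ in $\Gamma$.

\begin{sat}\label{main}
Let $D$ be admissible and $x\in\FX_k^*(D)$. There is $V(x)\in[0,\infty)$, positive if and only if the orbit of $x$ is infinite, such that for every disjoint or generating tuple $\vec\gamma^o$ we have
$$\lim_{L\to\infty}\frac1{L^d}\sum_{\vec\gamma\in\Gamma_x\bs\Gamma\vec\gamma^o}\delta_{\frac1L\ell_x(\vec\gamma)}=V(x)\cdot\mathfrak M_{\vec\gamma^o}$$
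in the weak-*-topology on $\BR^n_{\ge0}$. Here $\mathfrak M_{\vec\gamma^o}$ is the non-zero Radon measure defined in \eqref{eq M}, which does not depend on $x$.
\end{sat}

It turns out that $\ell_x$ has a natural extension to almost every measured lamination, and that
\begin{equation}\label{eq V}
V(x)=\FM\big(\Gamma_x\bs\{\lambda\in\ML\mid0<\ell_x(\lambda)\le1\}\big).
\end{equation}
Besides integral points, Theorem \ref{main} covers for instance the curves on the fiber of a closed fibered hyperbolic 3-manifold, counted by their length in the 3-manifold.

\begin{bem}
Theorem \ref{main counting} holds with the same proof for $\FX_k^*(D)$ and any admissible $D$. One can take for $D$ the ring of integers of an imaginary quadratic field with $0,\pm1$ removed. Our method gives no error term, and it does not apply to rings of integers with infinitely many units.
\end{bem}

The proof of Theorem \ref{main} has two main ingredients besides \cite{ES}. The first is a descent with linear control: a tuple of $\ell_x$-length $L$ can be moved by $\Gamma_x$ to one of hyperbolic length $O(L)$. We get it by adding a small multiple of a fixed metric to the pull-back of the metric of $\BH^3$, in such a way that the area stays bounded. This also reproves Whang's finiteness theorem, and the last step of the argument, from a short pants decomposition to a finite set of characters, follows his.

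The second ingredient is that, for every character, $\ell_x$ is continuous along curves converging to a typical lamination. For Kleinian surface groups continuity of length was studied by Thurston and Brock \cite{Brock}. Since our representations are not faithful, we adapt instead an argument of Damanik and Lenz \cite{DL} on cocycles over subshifts satisfying Boshernitzan's condition \cite{Bosh}. The descent confines the count to a compact set of currents, and continuity lets us pass to the limit there.
\medskip

Section \ref{sec preli} collects background. The descent is proved in Section \ref{sec descent} and the continuity in Section \ref{sec length}. We combine them in Section \ref{sec main} to prove Theorem \ref{main}, and deduce Theorem \ref{main counting} and Corollary \ref{kor dense} in Section \ref{sec counting}. Section \ref{sec examples} contains examples.

\section{Some background}\label{sec preli}

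We take all mapping class groups modulo the finite subgroup acting trivially on the set of curves. This does not affect the action of $\PMap(\Sigma)$ on $\FX_k$, because a point of $\FX_k$ is determined by its values on curves.

\subsection{Laminations and currents}
Our references are \cite{ES book,FLP}. Fix a hyperbolic metric on $\Sigma$ with geodesic boundary. All curves have their geodesic representatives in one compact subset of the interior. Let $\CC\supset\ML$ be the space of currents supported there. Hyperbolic length is a continuous and proper function $\Vert\cdot\Vert$ on $\CC$, and for a tuple we set $\Vert\vec\gamma\Vert=\sum\Vert\gamma_i\Vert$. The form $\iota$ is continuous, and $\iota(\mu,\mu')\le C\Vert\mu\Vert\Vert\mu'\Vert$. If $\sigma$ is a finite sum of curves which fills $\Sigma$, then $\iota(\sigma,\cdot)$ is comparable to $\Vert\cdot\Vert$, and for each $T$ only finitely many mapping classes satisfy $\Vert\phi\sigma\Vert\le T$.

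The measure $\FM$ is homogeneous of degree $d$, invariant under $\Map(\Sigma)$, and ergodic for every subgroup of finite index \cite{Masur ergodic,ES book}.

\begin{lem}\label{lem strict}
For almost every $\lambda\in\ML$, the map $m\mapsto\iota(\lambda,m)$ is injective on simple multicurves. Such a $\lambda$ has trivial stabilizer in $\Map(\Sigma)$.
\end{lem}

For closed surfaces this is in \cite{MS}.

\begin{proof}
The functions $\iota(\cdot,m)$ and $\iota(\cdot,m')$ are piecewise linear. If they agree on a set of positive measure, then they agree on a non-empty open cone $U$. Choose a finite set $E$ of curves whose intersection numbers determine a measured lamination, and a pseudo-Anosov class $\psi$ with attracting lamination in $U$. For large $j$ we have $\psi^jE\subset U$. Since $\psi^jE$ also determines measured laminations, $m=m'$. The first claim follows, as there are countably many pairs $m,m'$. If $\phi\lambda=\lambda$, then $\iota(\lambda,\phi\gamma)=\iota(\lambda,\gamma)$, so $\phi$ fixes every curve $\gamma$.
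\end{proof}

\subsection{Curve counting}
Let $\Delta_n\subset\BR_{\ge0}^n$ be the standard simplex. For a tuple $\vec\gamma^o$ of $n$ curves, consider the maps
$$\BD:\Delta_n\times\ML\to\CC^n,\ \ \BD(\vec a,\lambda)=(a_i\lambda)_i,\qquad \BI:\ML\to\BR^n_{\ge0},\ \ \BI(\lambda)=(\iota(\lambda,\gamma^o_i))_i.$$

\begin{sat}[Erlandsson--Souto]\label{thm ES}
Let $\Gamma\subset\Map(\Sigma)$ have finite index. There is a finite non-zero measure $\FQ$ on $\Delta_n$, with $\FQ(\partial\Delta_n)=0$, such that
$$\lim_{L\to\infty}\frac1{L^d}\sum_{\vec\gamma\in\Gamma\vec\gamma^o}\delta_{\frac1L\vec\gamma}=\BD_*(\FQ\otimes\FM).$$
If $\vec\gamma^o$ has trivial stabilizer in $\Gamma$, then $\FQ(U)=\kappa_\Gamma\cdot\BI_*\FM([0,1]\cdot U)$, where $\kappa_\Gamma>0$ depends only on $\Gamma$.
\end{sat}

For $\Gamma=\Map(\Sigma)$ this is \cite[Theorem 1.4 and Lemma 5.1]{ES}. To pass to a subgroup, choose $\Gamma_0\subset\Gamma$ normal and of finite index in $\Map(\Sigma)$. The full orbit splits into finitely many $\Gamma_0$-orbits, which $\Map(\Sigma)$ permutes transitively. Take a subsequence along which the counting measure of each of them converges. Each limit is $\Gamma_0$-invariant and bounded above by the limit for the full orbit. By ergodicity it has the form $\BD_*(\FQ'\otimes\FM)$, so it is $\Map(\Sigma)$-invariant. Hence all these limits coincide, and each $\Gamma_0$-orbit receives an equal share of the total. This gives the statement, with $\kappa_\Gamma=\kappa_{\Map(\Sigma)}/[\Map(\Sigma):\Gamma]$.

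The measure in Theorem \ref{main} is defined by
\begin{equation}\label{eq M}
\int F\,\mathrm d\mathfrak M_{\vec\gamma^o}=\int_{\Delta_n}\int_0^\infty F(t\vec a)\cdot d\cdot t^{d-1}\,\mathrm dt\,\mathrm d\FQ(\vec a).
\end{equation}
If $\vec\gamma^o$ has trivial stabilizer, then $\mathfrak M_{\vec\gamma^o}=\kappa_\Gamma\BI_*\FM$ by homogeneity.

We will use the following form of the continuous mapping theorem. It follows from Skorokhod's representation theorem and dominated convergence.

\begin{lem}\label{lem mapping}
Suppose that measures $L^{-d}\sum_{i\in I}\delta_{z_L(i)}$ on a locally compact separable metric space converge to a Radon measure $\mu$. Let $G_L(i)$ be uniformly bounded numbers which vanish unless $z_L(i)$ lies in a fixed compact set. Let $G$ be a measurable function such that, for $\mu$-almost every $z$, we have $G_{L_j}(i_j)\to G(z)$ whenever $L_j\to\infty$ and $z_{L_j}(i_j)\to z$. Then $L^{-d}\sum_iG_L(i)\to\int G\,\mathrm d\mu$.\qed
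\end{lem}

\subsection{Characters}
The ring of functions on the variety of all characters is finitely generated. It is free over the polynomial ring in the boundary traces, with basis the functions $t_m$ \cite{CM}. The ring $\CR_k$ is its quotient by the boundary conditions. The trace identity $\tr A\cdot\tr A'=\tr AA'+\tr A^{-1}A'$ expands any product of traces in this basis, with integer coefficients, by smoothing crossings. In particular a character is integral as soon as it is integral on curves and boundary components, and
$$v_\lambda(ff')\le v_\lambda(f)+v_\lambda(f').$$
Thus if $f_1,\dots,f_N$ generate $\CR_k$, then $\max_iv_\lambda(f_i)>0$ for every $\lambda\ne0$. Generating tuples exist, and they fill $\Sigma$. An element of $\PMap(\Sigma)$ fixing a generating tuple fixes every $t_\gamma$, and is therefore trivial.

Let $P$ be a pants decomposition and $\alpha\in P$. Cutting along the other curves of $P$ leaves $\alpha$ in a one-holed torus or a four-holed sphere $\Sigma_\alpha$. A curve in $\Sigma_\alpha$ is {\em dual} to $\alpha$ if it meets $\alpha$ once in the first case, or twice in the second. A {\em marking} is a pants decomposition together with a dual curve for each of its curves. Markings fill $\Sigma$, and they fall into finitely many $\Gamma$-orbits.

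If $\beta$ is dual to $\alpha$, there is a third curve $\beta'\subset\Sigma_\alpha$ with the following properties \cite{Goldman}. The numbers $a=x(\alpha)$, $b=x(\beta)$, $c=x(\beta')$ and the traces on $\partial\Sigma_\alpha$ determine the restriction of $x$ to $\Sigma_\alpha$. Moreover
\begin{equation}\label{eq fricke}
a^2+b^2+c^2\pm abc=A_1a+A_2b+A_3c+A_0,
\end{equation}
where the $A_i$ are polynomials in the traces on $\partial\Sigma_\alpha$.

\begin{lem}\label{lem marking}
Only finitely many non-degenerate points of $\FX_k$ take prescribed values on the curves of a given marking.
\end{lem}

\begin{proof}
By \eqref{eq fricke} there are finitely many possibilities for the restriction to each $\Sigma_\alpha$. Suppose that $\rho$ and $\rho'$ are non-degenerate and have the same character on every $\Sigma_\alpha$. Consider the tree dual to the preimage of $P$ in the universal cover. The stabilizer of a vertex $u$ is a pants group, on which $\rho$ is irreducible. So there is a unique $h_u\in\PGL_2\BC$ conjugating $\rho$ to $\rho'$ on this stabilizer. The stabilizers of adjacent vertices lie in a common conjugate of some $\pi_1\Sigma_\alpha$, on which $\rho$ and $\rho'$ are conjugate too. Hence $h_u=h$ does not depend on $u$. By uniqueness $h_{\gamma u}=\rho'(\gamma)h_u\rho(\gamma)^{-1}$, so that $\rho'(\gamma)=\pm h\rho(\gamma)h^{-1}$ for all $\gamma$. The sign is a homomorphism $\pi_1\Sigma\to\{\pm1\}$, and there are finitely many of those.
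\end{proof}

\section{Descent}\label{sec descent}

Fix $k$, an admissible set $D$, a finite index subgroup $\Gamma\subset\PMap(\Sigma)$, and a tuple $\vec\gamma^o$ which is disjoint or generating. In this section $C$ stands for constants which depend on these data but not on the character.

\begin{prop}\label{prop descent}
There is a finite set $E\subset\FX_k^*(D)$ with the following property. For every $x\in\FX_k^*(D)$ there is $\phi\in\Gamma$ such that
$$x\circ\phi\in E\quad\text{and}\quad\Vert\phi^{-1}\vec\gamma^o\Vert\le C\Big(1+\sum_i\ell_x(\gamma^o_i)\Big).$$
\end{prop}

Given $x=\tr\rho$, set $L=1+\sum\ell_x(\gamma_i^o)$ and $\sigma=\sum\gamma_i^o$. We look for a marking with bounded traces which meets $\sigma$ only $O(L)$ times. The next lemma provides one Riemann surface that controls both quantities. As usual, $\Ext$ denotes extremal length.

\begin{lem}\label{lem surface}
The interior of $\Sigma$ carries the structure $Y$ of a punctured Riemann surface such that, for every curve $\beta$,
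\begin{equation}\label{eq key}
\ell_x(\beta)+\frac{\iota(\beta,\sigma)}L\le C\sqrt{\Ext_Y(\beta)}.
\end{equation}
\end{lem}

\begin{proof}
We first construct a bounded, piecewise smooth metric $G$ on $\Sigma$ such that
\begin{enumerate}
\item[(i)] the area and the length of the boundary are at most $C$, and
\item[(ii)] every loop homotopic to a curve $\beta$ has length at least $\frac1C\big(\ell_x(\beta)+\iota(\beta,\sigma)/L\big)$.
\end{enumerate}
We need a remark on a matrix $A\in\SL_2\BC$ of spectral radius $e^\ell$. For every $o\in\BH^3$, there is a point within distance $\dist(o,Ao)$ of $o$ which $A$ moves by at most $2\ell+2$. Indeed, conjugating by the stabilizer of $o$ we can make $A$ upper triangular, with off-diagonal entry $b$. A diagonal conjugation which moves $o$ by $\log^+|b|\le\dist(o,Ao)$ then makes that entry at most $1$ in absolute value.

Fix a triangulation of $\Sigma$, in the sense of $\Delta$-complexes, in which each boundary component is a single edge. In the disjoint case we ask the same of each $\gamma_i^o$. Let $g_0$ be the metric in which the triangles are equilateral of side $1$. Any $\rho$-equivariant map from the vertices of $\widetilde\Sigma$ to $\BH^3$ extends to an equivariant map $f:\widetilde\Sigma\to\BH^3$. To define it, send edges to geodesics at constant speed, and cone off each triangle from a vertex. Since geodesic triangles have area at most $\pi$, the pull-back $f^*g_{\BH^3}$ has area at most $C$ on $\Sigma$. By convexity of the distance in $\BH^3$, the Lipschitz constant of $f$ is at most $C$ times the length of the longest image of an edge. Any loop homotopic to $\beta$ has $f^*g_{\BH^3}$-length at least $2\ell_x(\beta)$.
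\smallskip

\noindent{\em The generating case.} Fix a finite symmetric generating set $S$ of $\pi_1\Sigma$. The traces of the elements of $S\cup S^2$ are polynomials in the numbers $x(\gamma_i^o)$, so these elements have translation length at most $CL$. By \cite[Theorem 1.4]{BF}, for a finite set $S$ of isometries of $\BH^3$ the quantity $\inf_o\max_{s\in S}\dist(o,so)$ exceeds the largest translation length in $S\cup S^2$ by at most a universal constant. So there is a point $o$ moved at most $CL$ by every generator.

Choose one lift of each vertex. Send the lifts of interior vertices to $o$. By the remark above, we can send the lifts of boundary vertices to points within $CL$ of $o$ in such a way that the boundary edges have images of length at most $C$. Then $f$ is $CL$-Lipschitz. Set
$$G=f^*g_{\BH^3}+L^{-2}g_0.$$
If $\mu_1,\mu_2\le CL$ are the singular values of $df$ with respect to $g_0$, then the area element of $G$ is
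$$\sqrt{(\mu_1^2+L^{-2})(\mu_2^2+L^{-2})}\le(\mu_1+L^{-1})(\mu_2+L^{-1})\le\mu_1\mu_2+C.$$
This gives (i). A loop homotopic to $\beta$ has $g_0$-length at least $\iota(\beta,\sigma)/C$, and this gives (ii).
\smallskip

\noindent{\em The disjoint case.} Choose the images of the vertices so that the boundary edges have images of length at most $C$, and the edges $\gamma_i^o$ have images of length at most $CL$. Consider $f^*g_{\BH^3}+\eta g_0$, with $\eta\in(0,1)$ so small that the area is still at most $C$. Now cut along each $\gamma_i^o$ and insert a flat cylinder with the same circumference and of width $1/L$. Each cylinder has area at most $C$, so (i) holds for the resulting metric $G$. Collapsing the cylinders does not increase lengths, and a loop homotopic to $\beta$ crosses them at least $\iota(\beta,\sigma)$ times. Hence (ii) holds as well.
\smallskip

In both cases, attach to each boundary component a Euclidean unit disk with its center removed, using a gluing map of constant speed. Let $Y$ be the conformal structure of the resulting metric. This metric still has area at most $C$. A simple arc in one of the punctured disks, with endpoints on the unit circle, is homotopic relative to its endpoints to an arc of that circle making less than a full turn. The Euclidean length of the second arc is at most $\pi$ times that of the first. By (i), a simple loop in $Y$ can therefore be pushed into $\Sigma$ at the cost of a bounded factor in length. So (ii) remains true for simple loops in $Y$. Finally, in any conformal metric on $Y$, the infimal length of a simple loop in the class $\beta$ is at most $\sqrt{\mathrm{area}\cdot\Ext_Y(\beta)}$.
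\end{proof}

\begin{proof}[Proof of Proposition \ref{prop descent}]
Let $Y$ be as in Lemma \ref{lem surface}, and let $\ell_Y$ be length in its complete hyperbolic metric. By Maskit's inequality \cite{Maskit} we have $\Ext_Y\le\frac12\ell_Ye^{\ell_Y/2}$. By Bers' theorem \cite{Buser} there is a pants decomposition $P$ with $\ell_Y(P)\le C$. So \eqref{eq key} gives
\begin{equation}\label{eq P}
|x(\alpha)|\le C\ \text{ for all }\alpha\in P,\quad\text{and}\quad\iota(P,\sigma)\le CL.
\end{equation}
We claim that each $\alpha\in P$ has a dual curve $\beta$ with $|x(\beta)|\le C$ and $\iota(\beta,\sigma)\le CL$.

Since $D$ is finite in bounded sets, \eqref{eq key} provides $\epsilon>0$, independent of $x$, such that $\ell_Y(\alpha)<\epsilon$ forces $x(\alpha)\in[-2,2]$. If $\ell_Y(\alpha)\ge\epsilon$, then $\alpha$ has a dual curve of bounded $\ell_Y$-length, and the claim follows from \eqref{eq key}.

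Suppose that $\ell_Y(\alpha)<\epsilon$. As $x$ is non-degenerate, $a=x(\alpha)$ lies in the finite set $D\cap(-2,2)$. This set is then non-empty, so $D\subset\BR$. For any dual curve $\beta$, the numbers $b,c$ in \eqref{eq fricke} are real, and therefore
$$b^2+c^2\pm abc\ge(1-|a|/2)(b^2+c^2).$$
The coefficients in \eqref{eq fricke} are bounded by \eqref{eq P}. It follows that $|x(\beta)|\le C$ for {\em every} dual curve $\beta$.

It remains to find a dual curve which meets $\sigma$ at most $CL$ times. Realize $\sigma$ and $P$ in minimal position. The part of $\sigma$ in each pair of pants is a graph with at most $CL$ edges. Any two boundary components of that pair of pants are joined by a simple arc crossing each edge at most once. If $\Sigma_\alpha$ is a one-holed torus, join the two sides of $\alpha$ by such an arc and close it up along $\alpha$. If $\Sigma_\alpha$ is a four-holed sphere, join each side of $\alpha$ to a component of $\partial\Sigma_\alpha$, and connect the two arcs along $\alpha$. Then take the curve which encircles the resulting arc together with the two boundary components. In both cases we get a dual curve meeting $\sigma$ at most $CL$ times. This proves the claim.

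We have found a marking $\mu$ with $\iota(\mu,\sigma)\le CL$ on whose curves $x$ takes values in a fixed finite subset of $D$. Write $\mu=\phi\mu_0$, where $\phi\in\Gamma$ and $\mu_0$ is one of finitely many model markings. By Lemma \ref{lem marking}, $x\circ\phi$ belongs to a finite set $E$ independent of $x$. Since $\mu_0$ fills,
$$\Vert\phi^{-1}\vec\gamma^o\Vert\le C\iota(\mu_0,\phi^{-1}\sigma)=C\iota(\mu,\sigma)\le CL.\qedhere$$
\end{proof}

In particular $\FX_k^*(D)$ consists of finitely many $\Gamma$-orbits. Within one orbit we get:

\begin{kor}\label{kor descent}
For every $x\in\FX_k^*(D)$ there is $C$ such that every $\vec\gamma\in\Gamma\vec\gamma^o$ satisfies $\Vert s\vec\gamma\Vert\le C(1+\sum\ell_x(\gamma_i))$ for some $s\in\Gamma_x$.
\end{kor}

\begin{proof}
Write the points of $E$ in the orbit of $x$ as $x\circ\psi_1,\dots,x\circ\psi_l$ with $\psi_j\in\Gamma$. Given $\vec\gamma=\psi\vec\gamma^o$, apply Proposition \ref{prop descent} to $x\circ\psi$ to get $\phi$. Then $s\psi\phi=\psi_j$ for some $j$ and some $s\in\Gamma_x$. Hence $s\vec\gamma=\psi_j\phi^{-1}\vec\gamma^o$, and $\psi_j$ changes lengths by a bounded factor.
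\end{proof}

\section{The length of a typical lamination}\label{sec length}

The next result holds for all characters, with no discreteness assumption.

\begin{prop}\label{prop length}
There is a Borel set $\CG\subset\ML$ of full measure, invariant under scaling and under $\Map(\Sigma)$, with the following properties. Its elements are filling, uniquely ergodic, and satisfy the conclusion of Lemma \ref{lem strict}. For every character $x$ and every $\lambda\in\CG$ there is a number $\ell_x(\lambda)\ge0$ such that
$$\frac1{L_j}\ell_x(\gamma_j)\to\ell_x(\lambda)$$
whenever $\gamma_j$ are curves with $\frac1{L_j}\gamma_j\to\lambda$.
\end{prop}

Weighted curves are dense in $\ML$. So this property determines $\ell_x(\lambda)$. It also shows that $\ell_x$ is homogeneous and continuous on $\CG$, and that $\ell_{x\circ\phi}(\lambda)=\ell_x(\phi\lambda)$.

Let $\lambda$ be carried by a train track, and let $p$ be a train path with $|p|$ branches. We write $\lambda[p]$ for the transverse measure of the set of leaves running along $p$, and call $p$ {\em legal} if $\lambda[p]>0$. Item (2) below is Boshernitzan's condition.

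\begin{lem}\label{lem bosh}
Almost every $\lambda\in\ML$ is filling, uniquely ergodic, and carried by a train track $\tau$ such that:
\begin{enumerate}
\item for every $n$, all measured laminations close enough to $\lambda$ are carried by $\tau$, and have the same legal paths of length at most $n$ as $\lambda$;
\item for some $c>0$ there are arbitrarily large $n$ such that $\lambda[p]\ge c/n$ for all legal paths with $|p|\le n$.
\end{enumerate}
\end{lem}

\begin{proof}
View the boundary components as punctures. Under the map sending a quadratic differential to its horizontal and vertical foliations, the Masur--Veech measure corresponds to $\FM\otimes\FM$. On unit area differentials in moduli space it is finite and invariant under the Teichm\"uller flow \cite{Masur IET,Veech}. By Poincar\'e recurrence and Fubini, almost every $\lambda$ is the horizontal foliation of a differential $q$ in the principal stratum with the following two properties. First, $q$ has no horizontal saddle connection. Second, there are $\epsilon_0>0$ and arbitrarily large $t$ such that all saddle connections of $g_tq$ are longer than $\epsilon_0$. Here $g_t$ multiplies horizontal lengths by $e^{-t}$ and vertical ones by $e^t$. The lamination $\lambda$ is then filling, and it is uniquely ergodic by Masur's criterion \cite{Masur criterion}.

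Triangulate $q$ by saddle connections, with vertices at the zeros and punctures. Let $\tau$ be the dual train track. It carries $\lambda$ with positive weights, namely the heights of the edges. These heights are period coordinates, so varying them subject to the switch conditions gives a neighborhood of $\lambda$ in $\ML$.

A train path $p$ determines a chain of triangles, which we develop in the plane. If $p$ is legal, the horizontal segments following it fill a strip of height $\lambda[p]$, whose top and bottom each contain a vertex. As there are no horizontal saddle connections, the legality or illegality of a given path is decided by strict inequalities between heights of vertices. This proves (1).

The two vertices on the top and the bottom of the strip are joined by a saddle connection of height $\lambda[p]$ and of width at most $C_q|p|$. Take $t$ as above and let $n=\lfloor\epsilon_0e^t/2C_q\rfloor$. If $|p|\le n$, then in $g_tq$ this saddle connection has width at most $\epsilon_0/2$. So its height $e^t\lambda[p]$ is at least $\epsilon_0/2$. This proves (2).
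\end{proof}

\begin{proof}[Proof of Proposition \ref{prop length}]
The property to be proved is preserved by scaling and by mapping classes. It therefore suffices to prove it for $\lambda$ and $\tau$ as in Lemma \ref{lem bosh}.

Let $x=\tr\rho$. After choosing a maximal tree in $\tau$, every path $p$ determines a matrix $\rho(p)$. Let $h(p)$ be the logarithm of its operator norm, so that $2h(p)=\dist(o,\rho(p)o)$ for the standard base point $o\in\BH^3$. The function $h$ is subadditive, it is invariant under reversal of paths, and $0\le h(p)\le C_0|p|$ for some $C_0>0$.

Let $\CY$ be the space of oriented bi-infinite train paths $(\omega_i)_{i\in\BZ}$ all of whose finite subpaths are legal, and let $T$ be the shift. Let $w$ be the total weight of $\lambda$ on $\tau$. Giving the cylinder $[p]$ the mass $\lambda[p]/2w$ defines a $T$-invariant probability measure $\nu$. The space $\CY$ is either minimal, or the union of two minimal sets exchanged by reversal. Set
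$$h_N(\omega)=h(\omega_1\cdots\omega_N),\qquad\Lambda=\inf_N\frac1N\int h_N\,\mathrm d\nu.$$
We will show that $\ell_x(\lambda)=\Lambda w$ has the required property. Fix $\epsilon\in(0,C_0)$.
\smallskip

\noindent{\em Step 1: for all large $N$ we have $h_N\le(\Lambda+\epsilon)N$ on $\CY$.}
Choose $l$ with $\int h_l\,\mathrm d\nu<(\Lambda+\epsilon/2)l$. By unique ergodicity, the average of any $T$-invariant probability measure on $\CY$ and its reversal equals $\nu$. All such measures thus give $h_l$ the same integral, and so the Birkhoff averages of $h_l$ converge uniformly to $\int h_l\,\mathrm d\nu$. By subadditivity, $h_N\le\frac1l\sum_{i<N}h_l\circ T^i+O(l)$. The claim follows.
\smallskip

\noindent{\em Step 2: there are arbitrarily large even $N$ with $h_N\ge(\Lambda-\epsilon)N$ on $\CY$.}
Take a large $n$ as in Lemma \ref{lem bosh}(2), and an even $N\in[n/3,n/2]$. Suppose that a legal path $p$ of length $N$ has $h(p)<(\Lambda-\epsilon)N$. Put $M=\lfloor\epsilon N/4C_0\rfloor$ and $A_j=\bigcup_{i=0}^jT^{-i}[p]$. On $A_M$ we have
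$$h_N\le h(p)+2C_0M\le(\Lambda-\epsilon/2)N.$$
For $j\le M$ the set $A_j$ is a union of cylinders of length at most $n$. If $A_{j+1}\neq A_j$ for all $j<M$, then $\nu(A_M)\ge Mc/2wn$. Otherwise some $A_j$ satisfies $T^{-1}A_j\subset A_j$. Being closed and non-empty, it then contains a minimal set, and $\nu(A_M)\ge1/2$. In both cases $\nu(A_M)\ge c'$, where $c'>0$ does not depend on $n$. Step 1 holds for every $\epsilon$, so as $n\to\infty$ we get
$$\int h_N\,\mathrm d\nu\le\big(\Lambda+o(1)-c'\epsilon/2\big)N.$$
For large $n$ this contradicts the definition of $\Lambda$.
\smallskip

\noindent{\em Step 3: curves close to $\lambda$.}
Fix a large $N$ as in Step 2, and suppose that $\frac1{L_j}\gamma_j\to\lambda$. By Lemma \ref{lem bosh}(1), for large $j$ the curve $\gamma_j$ is a closed train path whose subpaths of length $N$ are legal for $\lambda$. Moreover $|\gamma_j|/L_j\to w$. Run around $\gamma_j$ forever, cut the resulting path into blocks $p_1,p_2,\dots$ of length $N/2$, and let $z_i=\rho(p_1\cdots p_i)o$. Steps 1 and 2 give
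$$\dist(z_i,z_{i+1})\le(\Lambda+\epsilon)N,\qquad\dist(z_i,z_{i+2})\ge2(\Lambda-\epsilon)N.$$
Since $\dist(z_0,z_i)/i\to N\ell_x(\gamma_j)/|\gamma_j|$, the first inequality shows that $\ell_x(\gamma_j)\le(\Lambda+\epsilon)|\gamma_j|$.

Together the two inequalities show that $\dist(z_i,z_{i+1})\ge(\Lambda-3\epsilon)N$, and that the Gromov products $(z_{i-1}|z_{i+1})_{z_i}$ are at most $2\epsilon N$. Let $\delta$ be the hyperbolicity constant of $\BH^3$. If $\Lambda>8\epsilon$ and $\epsilon N>2\delta$, then the four point condition gives $(z_0|z_{i+1})_{z_i}\le2\epsilon N+\delta$ for all $i$, by induction. Hence
$$\dist(z_0,z_{i+1})\ge\dist(z_0,z_i)+(\Lambda-8\epsilon)N,$$
and so $\ell_x(\gamma_j)\ge(\Lambda-8\epsilon)|\gamma_j|$. This last bound is trivial if $\Lambda\le8\epsilon$. As $\epsilon$ was arbitrary, $\ell_x(\gamma_j)/L_j\to\Lambda w$.
\end{proof}

We now study the $\Gamma_x$-invariant set
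$$\Omega_x=\{\lambda\in\CG\mid\ell_x(\lambda)>0\}.$$

\begin{lem}\label{lem proper}
For every $\lambda\in\Omega_x$ and $R>0$ there is a neighborhood $U$ of $\lambda$ in $\CC$ such that only finitely many $s\in\Gamma_x$ satisfy $\Vert s\mu\Vert\le R$ for some $\mu\in U$.
\end{lem}

\begin{proof}
Otherwise there are distinct $s_j\in\Gamma_x$ and currents $\mu_j\to\lambda$ with $\Vert s_j\mu_j\Vert\le R$. Consider a finite filling family of curves. After passing to a subsequence, one of its members $\alpha$ satisfies $L_j=\Vert s_j^{-1}\alpha\Vert\to\infty$, and $\frac1{L_j}s_j^{-1}\alpha$ converges to a non-zero measured lamination $\lambda'$. We have
$$\iota(\lambda',\lambda)=\lim\frac{\iota(\alpha,s_j\mu_j)}{L_j}=0.$$
So $\lambda'$ is a positive multiple of the filling and uniquely ergodic lamination $\lambda$. But $\ell_x(s_j^{-1}\alpha)=\ell_x(\alpha)$ is constant, and Proposition \ref{prop length} gives $\ell_x(\lambda')=0$. This is a contradiction.
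\end{proof}

Thus $\Gamma_x$ acts freely and properly discontinuously on $\Omega_x$, and we can define $V(x)\in[0,\infty]$ by \eqref{eq V}.

\begin{lem}\label{lem positive}
If $x$ is non-degenerate and $\ell_x(\alpha)>0$ for some curve $\alpha$, then $\FM(\Omega_x)>0$. In particular $V(x)>0$.
\end{lem}

\begin{proof}
Fix $\lambda_0\in\CG$. There is an open cone $U\ni\lambda_0$ such that $\alpha$ cuts the geodesic representatives of all curves in $U$ into arcs of uniformly bounded length. If not, longer and longer such arcs would accumulate on a geodesic lamination crossing neither $\alpha$ nor $\lambda_0$. This is impossible, because $\lambda_0$ is minimal and filling.

Take the base point on $\alpha$, and let $a\in\pi_1\Sigma$ be the loop around $\alpha$. Closing up the arcs along $\alpha$, we write any curve $\gamma\in U$ as $b_1\cdots b_N$. Here $N=\iota(\gamma,\alpha)$, and the $b_i$ belong to a fixed finite set. The image of $\gamma$ under the $n$-th power of the Dehn twist $T_\alpha$ is
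$$a^{\epsilon_1n}b_1a^{\epsilon_2n}b_2\cdots a^{\epsilon_Nn}b_N,$$
where $\epsilon_i=\pm1$ is the sign of the $i$-th crossing. Indices are read modulo $N$.

Let $e_1$ and $e_{-1}$ be eigenvectors of $\rho(a)$ with eigenvalues $u$ and $u^{-1}$, where $|u|>1$. We claim that $\rho(b_i)e_{\epsilon_{i+1}}$ is not a multiple of $e_{-\epsilon_i}$.
\begin{itemize}
\item If $\epsilon_{i+1}=-\epsilon_i$, then the $i$-th arc returns to the side of $\alpha$ from which it left. In this case $\langle a,b_i\rangle$ is the group of a pair of pants. If the claim failed, this group would have a common eigenvector.
\item If $\epsilon_{i+1}=\epsilon_i$, then the arc joins the two sides of $\alpha$, and $\langle a,b_iab_i^{-1}\rangle$ is the group of a pair of pants. If the claim failed, $e_{-\epsilon_i}$ would be a common eigenvector of this group.
\end{itemize}
Both are excluded by non-degeneracy.

Only finitely many triples $(\epsilon_i,b_i,\epsilon_{i+1})$ occur. So there are narrow cones $K_{\pm1}\subset\BC^2$ around $e_{\pm1}$, and a large $n$, both independent of $\gamma$, such that $\rho(a^{\epsilon_in}b_i)$ maps $K_{\epsilon_{i+1}}$ into $K_{\epsilon_i}$ and multiplies norms there by at least $e$. It follows that $\ell_x(T_\alpha^n\gamma)\ge\iota(\gamma,\alpha)$ for all curves $\gamma\in U$. By Proposition \ref{prop length} we get $\ell_x(T_\alpha^n\lambda)\ge\iota(\lambda,\alpha)>0$ for all $\lambda\in U\cap\CG$.
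\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec main}

Fix $x\in\FX_k^*(D)$ and a disjoint or generating tuple $\vec\gamma^o$. We have to show that the measures
$$\nu_L=\frac1{L^d}\sum_{\vec\gamma\in\Gamma_x\bs\Gamma\vec\gamma^o}\delta_{\frac1L\ell_x(\vec\gamma)}$$
converge to $V(x)\cdot\mathfrak M_{\vec\gamma^o}$, where $V(x)$ is given by \eqref{eq V}.

By Corollary \ref{kor descent} and Theorem \ref{thm ES}, for $R\ge1$ at most $CR^d$ classes in $\Gamma_x\bs\Gamma\vec\gamma^o$ satisfy $\sum\ell_x(\gamma_i)\le R$. So the measures $\nu_L$ are uniformly bounded on compact sets. For large $L$ they give mass $O(\epsilon^d)$ to the ball of radius $\epsilon$ about the origin. It therefore suffices to test them against a continuous, compactly supported function $F\ge0$ which vanishes near the origin.

We first replace the sum over classes by a weighted sum over tuples. By Corollary \ref{kor descent} there is $R$ such that, for $L\ge1$, every class with $F(\frac1L\ell_x(\vec\gamma))>0$ contains a tuple of hyperbolic length at most $RL$. Let $\theta:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,R]$, and equal to $0$ on $[2R,\infty)$. Set
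$$\Theta_L(\vec\gamma)=\sum_{\vec\gamma'\in\Gamma_x\vec\gamma}\theta\Big(\frac{\Vert\vec\gamma'\Vert}L\Big),\qquad w_L(\vec\gamma)=\frac{\theta(\Vert\vec\gamma\Vert/L)}{\max\{1,\Theta_L(\vec\gamma)\}}.$$
On a class where $F(\frac1L\ell_x(\vec\gamma))>0$ we have $\Theta_L\ge1$, so the weights $w_L$ add up to $1$. Hence
\begin{equation}\label{eq weighted}
\int F\,\mathrm d\nu_L=\frac1{L^d}\sum_{\vec\gamma\in\Gamma\vec\gamma^o}w_L(\vec\gamma)\,F\Big(\frac1L\ell_x(\vec\gamma)\Big).
\end{equation}
The summands are uniformly bounded, and they vanish unless $\Vert\vec\gamma\Vert\le2RL$. For $\lambda\in\Omega_x$ define in the same way
$$\Theta(\lambda)=\sum_{s\in\Gamma_x}\theta(\Vert s\lambda\Vert),\qquad w(\lambda)=\frac{\theta(\Vert\lambda\Vert)}{\max\{1,\Theta(\lambda)\}}.$$

Almost every point for the limit measure in Theorem \ref{thm ES} has the form $\BD(\vec a,\lambda)$, with $\lambda\in\CG$ and all $a_i>0$. Suppose that $L_j\to\infty$ and that $\frac1{L_j}\vec\gamma_j$ converges to such a point. Applying Proposition \ref{prop length} to each component, we get
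$$\frac1{L_j}\ell_x(\vec\gamma_j)\to\ell_x(\lambda)\vec a.$$
If $\ell_x(\lambda)=0$, the corresponding summands in \eqref{eq weighted} eventually vanish. Suppose instead that $\lambda\in\Omega_x$. The sum of the components of $\frac1{L_j}\vec\gamma_j$ converges to $\lambda$. So by Lemma \ref{lem proper}, for large $j$ only the tuples $s\vec\gamma_j$ with $s$ in a fixed finite subset of $\Gamma_x$ contribute to $\Theta_{L_j}(\vec\gamma_j)$. These tuples are distinct for large $j$, because $\lambda$ has trivial stabilizer. It follows that
$$\Theta_{L_j}(\vec\gamma_j)\to\Theta(\lambda)\quad\text{and}\quad w_{L_j}(\vec\gamma_j)\to w(\lambda).$$
Theorem \ref{thm ES} and Lemma \ref{lem mapping} now give
\begin{equation}\label{eq limit}
\lim_{L\to\infty}\int F\,\mathrm d\nu_L=\int_{\Delta_n}\int_{\Omega_x}w(\lambda)\,F(\ell_x(\lambda)\vec a)\,\mathrm d\FM(\lambda)\,\mathrm d\FQ(\vec a).
\end{equation}

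Next we remove the weight. Almost every $\BD(\vec a,\lambda)$ lies in the support of the limit measure, and is thus the limit of a sequence as above. If $F(\ell_x(\lambda)\vec a)>0$, then $\Theta_{L_j}(\vec\gamma_j)\ge1$ for large $j$. Therefore $\Theta(\lambda)\ge1$, which means that $\sum_{s\in\Gamma_x}w(s\lambda)=1$. Both $\ell_x$ and $\FM$ are $\Gamma_x$-invariant, so the right side of \eqref{eq limit} equals
$$\int_{\Delta_n}\int_{\Gamma_x\bs\Omega_x}F(\ell_x(\lambda)\vec a)\,\mathrm d\FM(\lambda)\,\mathrm d\FQ(\vec a).$$
By homogeneity, the set $\{\ell_x\le t\}\subset\Gamma_x\bs\Omega_x$ has measure $V(x)t^d$. Comparing with \eqref{eq M}, we obtain
$$\lim_{L\to\infty}\int F\,\mathrm d\nu_L=V(x)\int F\,\mathrm d\mathfrak M_{\vec\gamma^o}.$$
The left side is finite, and hence so is $V(x)$.

It remains to decide when $V(x)$ vanishes. If the orbit of $x$ is finite, then $\Gamma_x$ has finite index. There are then finitely many classes, and $V(x)=0$. Conversely, if $V(x)=0$, then $\ell_x$ vanishes on all curves by Lemma \ref{lem positive}. So every point in the orbit of $x$ takes values in the finite set $D\cap[-2,2]$ on all curves. A point of $\FX_k$ is determined by its values on a generating tuple, and so the orbit is finite.\qed

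\section{Asymptotic distribution of integral points}\label{sec counting}

Let $D$ be admissible and let $\CZ\subset\FX_k^*(D)$ be $\Gamma$-invariant. By Proposition \ref{prop descent}, $\CZ$ consists of finitely many orbits. Choose representatives $x_1,\dots,x_l$ for them and set
$$c(\CZ)=\kappa_\Gamma\big(V(x_1)+\dots+V(x_l)\big).$$
By Theorem \ref{main}, this number is finite, and it is positive if and only if $\CZ$ is infinite.

\begin{prop}\label{prop values}
Let $f_1,\dots,f_N$ be non-zero generators of $\CR_k$, and define $\vec v:\ML\to\BR_{\ge0}^N$ by $\vec v(\lambda)=(v_\lambda(f_i))_i$. Then, in the weak-*-topology,
$$\lim_{L\to\infty}\frac1{L^d}\sum_{y\in\CZ}\delta_{\frac1L(\log^+|f_i(y)|)_i}=c(\CZ)\cdot\vec v_*\FM.$$
\end{prop}

\begin{proof}
Let $\vec\gamma^o$ list the components of all the multicurves which occur in the expansions of the $f_i$. This tuple is generating, so it has trivial stabilizer in $\Gamma$. For each $x\in\CZ$, the rule $\phi\vec\gamma^o\mapsto x\circ\phi$ is therefore a bijection from $\Gamma_x\bs\Gamma\vec\gamma^o$ onto the orbit of $x$. It satisfies $\ell_x(\phi\vec\gamma^o)=\ell_{x\circ\phi}(\vec\gamma^o)$. Summing Theorem \ref{main} over the orbits in $\CZ$, we get
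\begin{equation}\label{eq points}
\lim_{L\to\infty}\frac1{L^d}\sum_{y\in\CZ}\delta_{\frac1L\ell_y(\vec\gamma^o)}=c(\CZ)\cdot\BI_*\FM.
\end{equation}

Suppose that $L_j\to\infty$ and $\frac1{L_j}\ell_{y_j}(\vec\gamma^o)\to\BI(\lambda)$, where $\lambda\in\CG$. All entries of $\BI(\lambda)$ are positive. For each multicurve $m$ occurring in one of the $f_i$ we thus have
$$\frac1{L_j}\log|t_m(y_j)|\to\iota(\lambda,m).$$
These limits are pairwise distinct by Lemma \ref{lem strict}. So in each $f_i(y_j)$ a single term dominates all the others, and
$$\frac1{L_j}\log^+|f_i(y_j)|\to v_\lambda(f_i).$$
The right side depends only on $\BI(\lambda)$. Moreover, each $t_{\gamma^o_i}$ is a polynomial in $f_1,\dots,f_N$. Hence, for $L\ge1$, a bound on $\frac1L\max_i\log^+|f_i(y)|$ gives a bound on $\frac1L\ell_y(\vec\gamma^o)$. We can thus apply Lemma \ref{lem mapping} to \eqref{eq points}, and the claim follows.
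\end{proof}

\begin{proof}[Proof of Theorem \ref{main counting}]
Take $D=\BZ$, $\Gamma=\PMap(\Sigma)$, $\CZ=\FX_k^*(\BZ)$ and $c(k)=c(\CZ)$. The map $\vec v$ is continuous and homogeneous, and it vanishes only at $0$. So $\vec v_*\FM$ is a homogeneous Radon measure, and it gives no mass to the set $\{\max_iu_i=1\}$. Now evaluate the measures in Proposition \ref{prop values} on the cube $[0,1]^N$, with $L=\log B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{kor dense}]
For (1) we may assume that $f$ is not constant. Then $v_\lambda(f)>0$ for all $\lambda\in\CG$. Apply Proposition \ref{prop values} to the generators $f_1,\dots,f_N,f$. The limit gives no mass to the set where the last coordinate vanishes. So only $o((\log B)^d)$ points of $\CZ$ of height at most $B$ satisfy $|f|\le1$. The total number of points of height at most $B$ has order $(\log B)^d$.

For (2), note that the ring of traces is finitely generated over $\BZ$, so $\CZ$ has finitely many reductions modulo $q$. Let $\Gamma$ be the kernel of the action of $\PMap(\Sigma)$ on these reductions. Each residue class in $\CZ$ is a union of $\Gamma$-orbits. Since $\PMap(\Sigma)$ normalizes $\Gamma$ and permutes the residue classes transitively, they all contain the same number of $\Gamma$-orbits. Any $\phi\in\PMap(\Sigma)$ preserves $\FM$, maps $\{0<\ell_{x\circ\phi}\le1\}$ onto $\{0<\ell_x\le1\}$, and conjugates $\Gamma_{x\circ\phi}$ to $\Gamma_x$. Hence $V(x\circ\phi)=V(x)$. So the constant in Proposition \ref{prop values} is the same for all residue classes.
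\end{proof}

\section{Examples}\label{sec examples}

\begin{bei}
Let $\Sigma$ be a one-holed torus. Then $\FX_k$ is the cubic surface
$$a^2+b^2+c^2-abc=k+2,$$
and $\ML=\BR^2/\pm1$. For the height $\max\{|a|,|b|,|c|\}$, the polyhedron in Theorem \ref{main counting} is the image of the hexagon $\max\{|p|,|q|,|p+q|\}\le1$. If $k\ne2$, a point is degenerate exactly when some curve has squared trace $4$ or $k+2$.

For $k=-2$ the non-degenerate integral points are the non-zero ones, and we recover Zagier's asymptotic formula. For $k=3$ the surface contains the line $(2,n,n+1)$, which shows that degenerate points have to be removed. For $k=8$ every integral point is non-degenerate, because neither $6$ nor $10$ is a square. The point $(0,1,3)$ then has an infinite orbit. Its stabilizer contains powers of the Dehn twists along two intersecting curves, so $\ell_x$ vanishes on infinitely many curves.
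\end{bei}

\begin{bei}
Suppose that $r\ge1$. Gluing ideal triangles with zero shears gives a finite area hyperbolic structure $X$ on the interior of $\Sigma$ with holonomy in $\mathrm{PSL}_2\BZ$. A lift $x$ of its holonomy is a non-degenerate integral point with infinite orbit. So for every such $\Sigma$ there is $k\in\{\pm2\}^r$ with $c(k)>0$. For this point $\Gamma_x$ is finite, and
$$V(x)=\frac{2^d}{|\Gamma_x|}\cdot\FM(\{\lambda\in\ML\mid\ell_X(\lambda)\le1\})$$
is a multiple of the volume which appears in \cite{M08}. In general $c(k)$ is a finite sum of volumes of the form \eqref{eq V}.
\end{bei}

\begin{bei}
Let $M$ be a closed hyperbolic 3-manifold fibering over the circle with fiber $\Sigma$. Lift its holonomy to $\SL_2\BC$, and let $x$ be the character of the restriction to the fiber. The set $D$ of traces of non-trivial elements of $\pi_1M$ is admissible, and $x\in\FX_k^*(D)$, with $k$ empty. Take $\Gamma=\Map(\Sigma)$. Then $\Gamma_x$ contains the monodromy, so there are infinitely many curves on $\Sigma$ of bounded length in $M$.

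Still, $V(x)>0$ by Lemma \ref{lem positive}. By Theorem \ref{main}, the number of $\Gamma_x$-orbits of curves of a given type on $\Sigma$ with length at most $L$ in $M$ is asymptotic to a positive multiple of $L^{6g-6}$. Moreover, the lengths in $M$ of the components of a random pants decomposition of the fiber follow the same law as on a hyperbolic surface.
\end{bei}

\end{document}
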